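\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{mtheorem}{Theorem}
\renewcommand{\themtheorem}{\Alph{mtheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\eps}{\varepsilon}
\newcommand{\no}{\noindent}

\begin{document}

\title{Special Lagrangian cones with links of arbitrary topology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the links of special Lagrangian cones with isolated singularities are subject to no homotopy restriction in any fixed range of degrees. Over every closed manifold there is a fibre bundle, with fibre as highly connected as we please, which is the link of such a cone in some $\C^l$. In particular every finitely presented group is the fundamental group of a link, and also of a complete embedded asymptotically conical special Lagrangian submanifold. The proof uses Clifford systems to convert minimal submanifolds of spheres into special Lagrangian cones.
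\end{abstract}

\maketitle

\section{Introduction}

Let $Y$ be a Calabi-Yau manifold with holomorphic volume form $\Omega$. The submanifolds of $Y$ calibrated by $\mathrm{Re}\,\Omega$ are its special Lagrangian submanifolds \cite{HL}. Both the proposal of Strominger, Yau and Zaslow \cite{SYZ} and any attempt to count these submanifolds require an understanding of their singularities. The basic local models \cite{Joyce5} are the \emph{regular} special Lagrangian cones in $\C^l$, those whose link $\Sigma\subset S^{2l-1}$ is a closed connected embedded submanifold. Such links are called \emph{special Legendrian}.

The first question about a singularity is its topological type. Haskins \cite{Haskins} showed that in $\C^3$ a spherical link forces the cone to be a plane, and that infinitely many cones have a torus as link. More tori were found in \cite{JoyceSym,CM}. Links of higher genus were constructed by Haskins and Kapouleas \cite{HK1}, and embedded ones by Heller, Pedit and Ouyang \cite{HPO}. In higher dimensions there are homogeneous links, and twisted products of known links with a circle \cite{CLU,HK2,LZ}, which give infinitely many topological types in each dimension. Mironov's construction \cite{Mironov,MP} produces examples from intersections of diagonal real quadrics, whose homology can be complicated \cite{BM}. In all these families the fundamental group is of a special kind, and it is natural to ask whether the special Lagrangian equation restricts the homotopy type of a link. Our main result says that, once the dimension is allowed to grow, it does not.

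\begin{mtheorem}\label{main}
Let $M$ be a closed connected smooth manifold and let $r\ge1$. For infinitely many $l$ there is a regular special Lagrangian cone in $\C^l$ whose link is the total space of a smooth fibre bundle over $M$ with $r$-connected fibre.
\end{mtheorem}

If $r\ge\dim M$ the bundle has a section, so every closed connected manifold is a retract of a link. Some fibre is needed in general, since a link is orientable and its complexified tangent bundle is stably trivial. (See \cite{HP} for further consequences of this kind of soft restriction.)

\begin{mtheorem}\label{groups}
Let $X$ be a finite connected simplicial complex and let $r\ge1$.

\no(i) There is a regular special Lagrangian cone whose link admits a map to $X$ inducing isomorphisms on $\pi_j$ for all $j\le r$.

\no(ii) There is a complete, properly embedded, asymptotically conical special Lagrangian submanifold of some $\C^l$ admitting such a map.

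\no In particular every finitely presented group is the fundamental group of a link, and of a submanifold as in (ii).
\end{mtheorem}

Thus there are isolated special Lagrangian singularities whose local fundamental group is not residually finite, or has unsolvable word problem. Theorem \ref{groups} is a counterpart of the theorem of Kapovich and Koll\'ar \cite{KK} on links of isolated complex singularities. It is worth noting that our singularities are exact cones. The link of a \emph{complex} cone with an isolated singularity is a circle bundle over a projective manifold, and its fundamental group is far from arbitrary. The dimension $l$ in our theorems is large and we do not estimate it. We say nothing about which links occur in a given dimension.

The cones come from a general passage from minimal submanifolds to special Legendrian ones. A \emph{Clifford system} on $\R^l$ is a collection $P_0,\dots,P_n$ of symmetric matrices with $P_iP_j+P_jP_i=2\delta_{ij}$. For given $n$ they exist whenever $l$ is divisible by a suitable power of two \cite{FKM}. Write $P_v=\sum v_jP_j$. To a closed submanifold $Z\subset S^n$ we associate
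\begin{equation}\label{sigmaZ}
\Sigma_Z=\Big\{\tfrac1{\sqrt2}(x+iP_ax):\ a\in Z,\ x\in S^{l-1},\ \ip{P_vx}{x}=0\text{ for all }v\in T_aZ\Big\}.
\end{equation}
Recall that $Z$ is \emph{austere} if the spectrum of each shape operator is symmetric about $0$.

\begin{mtheorem}\label{austere}
Let $Z^d\subset S^n$ be a closed connected embedded submanifold, $0<d<n$, and let $l>2n$. Then $\Sigma_Z$ is an embedded Legendrian submanifold of $S^{2l-1}$, and it fibres over $Z$ with $(l/2-d-1)$-connected fibre. Up to a constant phase it is special Legendrian if and only if $Z$ is austere.
\end{mtheorem}

This is a variant of the conormal bundle construction of Harvey and Lawson \cite{HL} (see also \cite{KM}). Its advantage is that the singularity is always isolated. Austerity is a very overdetermined condition. The key point of the paper is that for large $l$ it can be replaced by minimality.

\begin{mtheorem}\label{transfer}
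Let $Z^d\subset S^n$, $0<d<n$, be a closed connected embedded minimal submanifold which is invariant under a compact group $G\subset \mathrm O(n+1)$. Suppose that $Z$ has no nonzero $G$-invariant Jacobi field. Then for every Clifford system $P_0,\dots,P_n$ with $l$ sufficiently large, $S^{2l-1}$ contains an embedded special Legendrian submanifold diffeomorphic to $\Sigma_Z$.
\end{mtheorem}

The strategy is as follows. A Clifford system lifts Legendrian submanifolds of the $1$-jet space of $S^n$ to Legendrian submanifolds of $S^{2l-1}$. The lift has Lagrangian angle $lt+\vartheta$, where $t$ is the height function and $\vartheta$ does not depend on $l$. Conormal bundles have $t=0$, so they solve the problem to leading order as $l\to\infty$. The obstruction at the next order is the mean curvature of $Z$, and the later ones are removed by inverting its Jacobi operator. This gives solutions to any order in $1/l$. We perturb them to exact solutions by showing that the inverse of the linearized operator grows at most polynomially in $l$. To deduce Theorem \ref{main} we need submanifolds $Z$ of prescribed topology without invariant Jacobi fields. We obtain these by equivariant methods \cite{HsL}, arranging that the volume of the orbits is sharply peaked along an intersection of quadrics.

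The paper is organized as follows. Section 2 describes the lift and proves Theorem \ref{austere}. Section 3 supplies the submanifolds $Z$. In Section 4 we set up the equation near a conormal bundle and solve it to arbitrary order. Section 5 contains the linear estimate and the proofs of Theorems \ref{transfer}, \ref{main} and \ref{groups}.

\section{Special Legendrian links and Clifford systems}

\subsection{The Lagrangian angle}
The contact form of $S^{2l-1}$ is $\alpha=\ip{iz}{dz}$. If $\Sigma$ is Legendrian, the cone on $\Sigma$ is Lagrangian. Its \emph{angle} $\theta:\Sigma\to\R/\pi\Z$ is the argument of the complex determinant of a real basis of its tangent space. If $\theta$ is constant then $\Sigma$ is minimal, and after multiplication by a unit scalar and a choice of orientation it is special Legendrian \cite{HL}.

Consider a family of Legendrian immersions with velocity $V$, and put $\alpha(V)=2\varphi$. The normal velocity of the cones is $i\nabla F$ with $F=|z|^2\varphi$, and this changes the angle at the rate $\Delta F$. Hence
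\begin{equation}\label{variation}
\dot\theta=(\Delta_\Sigma+2l)\varphi+d\theta(V^{T}),
\end{equation}
where $V^T$ is the tangential part of $V$.

\subsection{Lifting Legendrian submanifolds}
Fix a Clifford system $P_0,\dots,P_n$ on $\R^l$ with $l>2n$, and put
$$m=l/2-n.$$
Let $\mathcal J=\{(b,y,t):b\in S^n,\ y\in T_bS^n,\ t\in\R\}$, with contact form $\alpha_0=dt+\frac12\ip{y}{db}$. We write $Dy$ for the covariant differential of $y$, and $\Gamma=I-y\otimes y$, an endomorphism of $T_bS^n$.

Call a compact $C^2$ Legendrian submanifold with boundary $\Lambda\subset\mathcal J$ \emph{admissible} if $|y|<1$ in its interior, if $|y|=1$ and $d|y|\neq0$ along its boundary, and if
$$\cM=Dy+i\,\Gamma\,db:\ T\Lambda\otimes\C\to T_bS^n\otimes\C$$
is everywhere invertible. Computed in real bases, $\det\cM$ has a well defined argument modulo $\pi$.

For $b\in S^n$ and $x\in S^{l-1}$ define $\mathbf y(b,x)\in T_bS^n$ by $\ip{\mathbf y}{v}=\ip{P_vx}{x}$. Note that $|\mathbf y|\le1$. The \emph{lift} of $\Lambda$ is
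$$\Sigma(\Lambda)=\{(b,y,t;x)\in\Lambda\times S^{l-1}:\mathbf y(b,x)=y\},$$
and it is mapped to $S^{2l-1}$ by
$$z=Ux,\qquad U=\tfrac1{\sqrt2}\,e^{it}(1+iP_b).$$
The matrix $U$ is unitary. Since $P_b$ has eigenvalues $\pm1$ with equal multiplicity, $\det U=e^{ilt}$.

\begin{prop}\label{lift}
Let $\Lambda$ be admissible. Then $\Sigma(\Lambda)$ is a closed $C^2$ manifold and $z$ is a Legendrian immersion. Moreover:

\no(i) The angle is $\theta=lt+\arg\det\cM$.

\no(ii) Over the interior of $\Lambda$, the projection $\Sigma(\Lambda)\to\Lambda$ is a Riemannian submersion for the metric
\begin{equation}\label{metric}
g=\tfrac14\big(\ip{\Gamma^{-1}Dy}{Dy}+\ip{\Gamma\,db}{db}\big),
\end{equation}
and the volume of its fibres is a constant multiple of $(1-|y|^2)^{m/2}$.

\no(iii) We have $(z^{T}P_jz)_{j=0}^n=e^{2it}(y+ib)$. If this function is injective on $\Lambda$, then $z$ is an embedding.
\end{prop}

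\begin{proof}
For $v,v'\perp b$ the Clifford relations give
$$\ip{P_vx}{P_{v'}x}=\ip{v}{v'},\quad \ip{P_bP_vx}{x}=0,\quad \ip{P_vx}{P_bP_{v'}x}=-\ip{v}{v'}\ip{P_bx}{x}.$$
Define $T:T_bS^n\to x^\perp$ by $Tv=P_vx-\ip{\mathbf y}{v}x$, so that $T^*T=\Gamma$. Put $\xi=dx+\frac12P_bP_{db}x$, a form with values in $x^\perp$. Differentiating $z=Ux$, and differentiating $\ip{P_vx}{x}$ with $v$ parallel along $b$, we find
\begin{equation}\label{dz}
U^{-1}dz=\xi+\tfrac i2\,T\,db+i\alpha_0\,x,\qquad D\mathbf y=2T^*\xi .
\end{equation}
In particular $z^*\alpha=\alpha_0$.

Extend $\Lambda$ slightly beyond its boundary; since $|\mathbf y|\le 1$ this does not change $\Sigma(\Lambda)$. The map $T^*$ is onto if $|y|<1$. If $|y|=1$ its image is $y^\perp$, and there $\ip{y}{Dy}\ne0$ on $\Lambda$. So the equation $\mathbf y=y$ is transverse, and $\Sigma(\Lambda)$ is a closed manifold of dimension $l-1$. If $dz$ kills a tangent vector then $\xi$, $Dy$ and $\Gamma db$ vanish on it, so the vector is zero because $\cM$ is invertible. Thus $z$ is a Legendrian immersion.

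Where $|y|<1$, the tangent space of the cone is by \eqref{dz} the image under $U$ of the orthogonal sum
$$\ker T^*\ \oplus\ \tfrac12\,T(\Gamma^{-1}Dy+i\,db)(T\Lambda),$$
with $\ker T^*$ taken in $\R^l$. This gives (i) and \eqref{metric} there. The points with $|y|=1$ have positive codimension, so (i) holds everywhere.

For fixed $b$ the components of $\mathbf y$ are functions on $S^{l-1}$ with $\Delta \mathbf y_j=-2l\mathbf y_j$ and $\ip{\nabla \mathbf y_j}{\nabla \mathbf y_k}=4\Gamma_{jk}$. So the operator $4\Gamma_{jk}\partial_j\partial_k-2l\,y\cdot\partial$ is symmetric for the push-forward of the round measure. This forces the density of that measure to be a multiple of $(1-|y|^2)^{(m-1)/2}$. The Jacobian of $\mathbf y$ is a multiple of $(1-|y|^2)^{1/2}$, and the coarea formula completes (ii).

Finally $(1+iP_b)P_v(1+iP_b)$ equals $2P_v$ for $v\perp b$, and equals $2i$ for $v=b$. This gives the formula in (iii). If the function is injective then $z$ determines the point of $\Lambda$, and hence also $x=U^{-1}z$.
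\end{proof}

\subsection{Conormal bundles}
Let $D=\{(a,\eta):a\in Z,\ \eta\in N_aZ,\ |\eta|\le1\}$ be the unit disc bundle of the normal bundle $NZ$ of $Z$ in $S^n$. Let $\Lambda_0$ be its image under $(a,\eta)\mapsto(b,y,t)=(a,\eta,0)$.

\begin{proof}[Proof of Theorem \ref{austere}]
Split $TD$ using the normal connection, and let $A_\eta$ be the shape operator. Then $\cM$ is $i-A_\eta$ on horizontal vectors and the identity on vertical vectors. So $\Lambda_0$ is admissible, and its lift is $\Sigma_Z$. It is embedded because $\eta+ia$ is injective. If $\kappa_j(\eta)$ are the eigenvalues of $A_\eta$, the angle is
\begin{equation}\label{conormal}
\theta=d\,\frac\pi2+\sum_j\arctan\kappa_j(\eta).
\end{equation}
Expanding in powers of $\eta$, we see that this is constant exactly when all odd powers of every $A_\eta$ are traceless, that is, when $Z$ is austere.

The projection $\Sigma_Z\to Z$ is a proper submersion. Choose an orthonormal basis $e_1,\dots,e_d$ of $T_aZ$, and split $x=x_++x_-$ into eigenvectors of $P_{e_1}$. The fibre is given by $|x_\pm|^2=\frac12$ and $x_-\perp P_{e_j}x_+$ for $j\ge2$. It is therefore an $S^{l/2-d}$-bundle over $S^{l/2-1}$.
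\end{proof}

\section{Minimal submanifolds without invariant Jacobi fields}

The purpose of this section is to supply the input for Theorem \ref{transfer}. Its notation is independent of the rest of the paper.

\begin{prop}\label{input}
Let $M$ be a closed connected hypersurface in a Euclidean space of dimension at least $3$, and let $r\ge1$. There are a compact group $G\subset \mathrm O(n+1)$ and a $G$-invariant embedded minimal submanifold $Z\subset S^n$ with no nonzero invariant Jacobi field, such that $Z$ is diffeomorphic to $M\times F$ with $F$ an $r$-connected closed manifold.
\end{prop}

\subsection{Weighted volume and constraints}
Let $W$ be a smooth function on a Riemannian manifold. A closed embedded submanifold is \emph{$W$-minimal} if it is critical for $\int e^W d\vol$. It is \emph{nondegenerate} if the second variation has no kernel on normal fields. By the implicit function theorem, a nondegenerate $W$-minimal submanifold persists, and stays nondegenerate, when the metric and $W$ are perturbed slightly in $C^\infty$ near it.

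The next lemma replaces a constraint by a steep weight. The linearized operator is resonant for many values of the parameter. We avoid these by the method of \cite{MM,MMP}.

\begin{lemma}\label{penalty}
Let $W$ be a smooth function on an open set $\mathcal U\subset\R^N$, let $q:\mathcal U\to\R^k$ be a submersion, and let $\mathcal C=q^{-1}(0)$. Suppose that $M$, of dimension $d\ge1$, is a nondegenerate $W$-minimal submanifold of $\mathcal C$. (We allow $M=\mathcal C$.) Then there is a sequence of real numbers $K\to\infty$ for which $\mathcal U$ contains nondegenerate $(W-K|q|^2)$-minimal submanifolds converging to $M$ in $C^2$.
\end{lemma}

\begin{proof}
Split the normal bundle of $M$ in $\R^N$ as $N_1\oplus N_2$, with $N_1$ tangent and $N_2$ normal to $\mathcal C$. For a small normal field $\phi$ the weighted volume of the graph of $\phi$ is
$$A_K(\phi)=\int_M\mu(x,\phi,\nabla\phi)\,e^{-K|q(x+\phi)|^2},$$
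where $\mu$ is the $W$-weighted volume density. Put $\eps=1/(2K)$. With an extra unknown $\pi:M\to\R^k$, the Euler--Lagrange equation reads
$$\Big(H-\nabla W+\sum\pi_j\nabla q_j\Big)^\perp=0,\qquad q(x+\phi)=\eps\pi .$$
For $\eps=0$ this is the constrained problem, and it has a solution $(0,\pi_0)$. The linearization there is bijective on smooth sections. Indeed the second equation determines the $N_2$-part of $\phi$. The $N_1$-part of the first equation then determines the rest of $\phi$, by nondegeneracy, and its $N_2$-part determines $\pi$. So the system has a formal power series solution. Given $\nu$, truncation gives a polynomial $\phi_\eps=O(\eps)$ at which the gradient of $A_K$ is $O(\eps^\nu)$ in every $C^j$ norm.

Let $L_K$ be the symmetric operator representing the Hessian of $A_K$ at $\phi_\eps$. The function $Kq(x+\phi_\eps)$ is smooth in $\eps$ up to $\eps=0$. Hence differentiating $A_K$ twice gives
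$$L_K=S_\eps-KB,\qquad B=2e^{W}dq^*dq .$$
Here $B\ge0$ is a bundle map with kernel $N_1$, and $S_\eps$ is a family of symmetric elliptic operators with positive symbol, smooth up to $\eps=0$. On sections of $N_1$ the quadratic form of $S_0$ is
$$\psi\mapsto\int_M\mu''(\psi,\psi)-e^W\pi_0\cdot d^2q(\psi,\psi).$$
This is the second variation of $M$ within $\mathcal C$, so the compression of $S_0$ to $N_1$ is invertible.

Suppose $L_K\psi=\lambda\psi$ with $\|\psi\|_{L^2}=1$ and $|\lambda|\le\delta$. G\aa rding's inequality gives $\|\psi\|_{H^1}^2\le CK$. The $N_1$-part of the eigenvalue equation, measured in $H^{-2}$, gives $\|\psi_1\|_{L^2}\le C(\delta+\eps+\|\psi_2\|_{L^2})$. So for a fixed small $\delta$ and large $K$ the norm of $\psi_2$ is bounded below, and
$$\ip{\partial_KL_K\psi}{\psi}=-\ip{B\psi}{\psi}+O(K^{-1})\le-c<0 .$$
The ordered eigenvalues $\lambda_j(K)$ are locally Lipschitz, and we conclude that each decreases at rate at least $c$ while it lies in $[-\delta,\delta]$. By Weyl's law only $O(K_0^{d/2})$ of them enter this interval for $K\in[K_0,2K_0]$. So the set of such $K$ for which some $|\lambda_j(K)|\le K_0^{-d}$ has measure $O(K_0^{-d/2})$. Choose $K$ outside this set.

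Schauder estimates and interpolation now bound $L_K^{-1}:C^{0,1/2}\to C^{2,1/2}$ by $CK^a$, with $a$ independent of $\nu$. Enlarging $a$, the same quantity bounds the second derivative of the gradient of $A_K$ on the ball of radius $1/K$ about $\phi_\eps$. For $\nu>3a+1$ the contraction mapping principle gives a critical point within $O(K^{a-\nu})$ of $\phi_\eps$, and its Hessian is invertible.
\end{proof}

\subsection{Proof of Proposition \ref{input}}

\no\emph{Step 1: quadrics.} We use a standard device. The hypersurface $M$ is the regular zero set of a smooth function. By polynomial approximation it is diffeomorphic to a component of the zero set of a polynomial, along which the differential does not vanish. Add a variable $u_0$ subject to $u_0^2=1$. For each monomial of degree at least two, up to the degree of the polynomial, add a variable $u$ subject to $u_0u=u'u''$, where $u',u''$ represent monomials of lower degree. The polynomial equation becomes $u_0\cdot(\text{linear form})=0$. Thus we may regard $M$ as a component of a set $\{f_1=c_1,\dots,f_{s'}=c_{s'}\}$ in a vector space $E$, where the $f_j$ are quadratic forms with independent differentials along $M$.

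Write $\dim E=s-1$, so that $s\ge5$ and $s'\le s-1$. Identify $E$ with
$$\Big\{u\in\R^s:\sum2^iu_i=0\Big\},\qquad |u|^2=\sum2^iu_i^2 .$$
For each of the $P=s(s-1)/2$ pairs $J=\{i,j\}$ put $d_J(u)=(u_i-u_j)^2$ and $w_J=2^{i+j}$. The $d_J$ are a basis of the quadratic forms on $E$, and $\sum w_Jd_J$ is a multiple of $|u|^2$. So our equations say that $(d_J(u))_J$ lies in an affine subspace of $\R^P$, of dimension
$$p=P-s'\ge s-1.$$
Parametrize this subspace by an affine map $(a_J)$ on $\R^p$, translated so that the points coming from $M$ have positive coordinates. On $E\times\R_+^p$ put
$$q_J(u,x)=d_J(u)-a_J(x_1^2,\dots,x_p^2).$$
Then $(q_J)$ is a submersion along a component of its zero set diffeomorphic to $M$. By Lemma \ref{penalty} there are $K>0$ and a nondegenerate $W_1$-minimal copy $M_1$ of $M$ in $E\times\R^p_+$, where
$$W_1=-K\sum w_Jq_J^2 .$$

\medskip\no\emph{Step 2: a Stiefel manifold.} Let $\kappa$ be a large integer, $k_i=2^i\kappa$ and $k=\sum k_i$. Write $\R^k=\bigoplus\R^{k_i}$, with projections $\pi_i$. Put
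$$G_0=\SO(k)\times\prod_{i<s}\SO(k_i),\qquad H_0=\prod_{i\le s}\SO(k_i),$$
where $H_0$ is embedded by $(h_i)\mapsto(\bigoplus h_i,h_1,\dots,h_{s-1})$. Then $G_0/H_0=\SO(k)/\SO(k_s)$ is $(k_s-1)$-connected. Its isotropy representation is the sum of the subspaces $\fm_J=\R^{k_i}\otimes\R^{k_j}$ and $\fm_i=\Lambda^2\R^{k_i}$, $i<s$, of $\mathfrak{so}(k)$. These are irreducible, nontrivial and pairwise inequivalent.

Let $V_\beta$ run over the following $G_0$-modules, which we list with their $H_0$-fixed vectors.
\begin{itemize}
\item Traceless symmetric $k\times k$ matrices. The fixed vectors are $\kappa^{-1/2}\sum u_i\pi_i$ with $u\in E$.
\item $p$ trivial lines, with coordinates $x_1,\dots,x_p$.
\item For each pair $I=\{i,j\}$, the module $\Lambda^{k_i+k_j}\R^k$. The fixed vectors are the multiples $v_I$ of the unit volume element of $\R^{k_i}\oplus\R^{k_j}$, because different subsets of the $k_i$ have different sums.
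\item For each $i<s$, the module $\R^k\otimes\R^{k_i}$. The fixed vectors are the multiples $v_i$ of the inclusion, normalized to have length one.
\end{itemize}
Let $\R^N$ be the sum of the fixed spaces. For a vector in $\R^N$ let $y_\beta$ be the squared norm of its component in $V_\beta$; thus $y_I=v_I^2$ and $y_i=v_i^2$. By Schur's lemma the metric of its orbit is diagonal. Applying an elementary rotation, we find that the coefficients on $\fm_J$, $J=\{i,j\}$, and on $\fm_i$ are
$$Q_J=\frac2\kappa\,d_J(u)+\sum_IA_{JI}\,y_I+\frac{y_i}{k_i}+\frac{y_j}{k_j},\qquad Q_i=\frac{2y_i}{k_i}.$$
Here $y_s=0$, and $A_{JI}$ is $1$ if $|I\cap J|=1$ and $0$ otherwise. The matrix $A$ is the adjacency matrix of the triangular graph. Its eigenvalues are $2(s-2)$, on the constant vectors, together with $s-4$ and $-2$. So it is invertible. Up to a constant, the logarithm of the volume of the orbit is
$$W_0=\tfrac12\sum_J\kappa^2w_J\log Q_J+\tfrac12\sum_{i<s}\dim\fm_i\,\log Q_i .$$

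Define $R$ by $\kappa^2=4KR^4$. Let $\mathcal C\subset\R^N$ be given by $v_i,v_I>0$ and the $P+s-1$ equations
$$y_i=2^i,\qquad \sum_IA_{JI}\,y_I+\frac{y_i}{k_i}+\frac{y_j}{k_j}=\frac2\kappa\big(R^2-a_J(x_1^2,\dots,x_p^2)\big).$$
These have the form $\ell_\gamma(y)=0$ with each $\ell_\gamma$ affine, and they are transverse. Over a bounded neighbourhood of $M_1$ they give
$$y_I=\frac1{2(s-2)\sqrt K}+O(\kappa^{-1})$$
in $C^\infty$. So there $\mathcal C$ is a graph over $E\times\R_+^p$, and its metric tends to the Euclidean one as $\kappa\to\infty$. On $\mathcal C$ the $Q_i$ are constant and $Q_J=\frac2\kappa(R^2+q_J)$. Hence
$$W_0|_{\mathcal C}=\text{const}+\frac{\kappa^2}{2R^2}\sum w_Jq_J-K\sum w_Jq_J^2+O(R^{-2}).$$
The second term is an affine function of $|u|^2,x_1^2,\dots,x_p^2$. So there is an affine function $\lambda(y)$, depending on $\kappa$, such that $(W_0+\lambda)|_{\mathcal C}\to W_1$ smoothly. Fix $\kappa>r$ so large that $M_1$ persists in $\mathcal C$. A second application of Lemma \ref{penalty} gives $K'>0$ and a nondegenerate $W_2$-minimal copy $M_2$ of $M$ in $\R^N$, where
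$$W_2=W_0+\lambda(y)-K'\sum_{\gamma=1}^{P+s-1}\ell_\gamma(y)^2 .$$
All of the coordinates $x_j,v_I,v_i$ are positive on $M_2$.

\medskip\no\emph{Step 3: spheres.} We now realize $W_2-W_0$, approximately, by orbit volumes. Add one more trivial line $V_*$, with coordinate $v_*$. For $\gamma=1,\dots,P+s$ choose integers $n_\gamma>r+2$ and degrees $d_{\gamma\beta}\ge1$. Let $\mathcal H_{\gamma\beta}$ be the space of spherical harmonics of degree $d_{\gamma\beta}$ on $S^{n_\gamma}$. Put
$$V=\bigoplus_\beta\Big(V_\beta\otimes\bigotimes_\gamma\mathcal H_{\gamma\beta}\Big),\quad G=G_0\times\prod\SO(n_\gamma+1),\quad H=H_0\times\prod\SO(n_\gamma).$$
Each $\mathcal H_{\gamma\beta}$ has one fixed line, spanned by the zonal harmonic. So $V^H=\R^N\oplus\R$. The manifold $F=G/H=G_0/H_0\times\prod S^{n_\gamma}$ is $r$-connected. The orbit metric is as before on $G_0/H_0$, and its coefficient on $S^{n_\gamma}$ is
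$$n_\gamma^{-1}\sum_\beta e_{\gamma\beta}\,y_\beta,\qquad e_{\gamma\beta}=d_{\gamma\beta}(d_{\gamma\beta}+n_\gamma-1).$$
Regard the part $v_*>0$ of the sphere of radius $\rho$ in $V^H$ as a graph over $\R^N$. There the logarithm of the orbit volume is, up to a constant,
$$W_3=W_0+\sum_\gamma\frac{n_\gamma}2\log\big(1+c_\gamma(y)\big),\qquad c_\gamma(y)=\rho^{-2}\sum_{\beta\ne*}\Big(\frac{e_{\gamma\beta}}{e_{\gamma*}}-1\Big)y_\beta .$$
For fixed $\rho$ and $n_\gamma$, any linear function with coefficients greater than $-\rho^{-2}$ can be approximated by $c_\gamma$. This remains true if we prescribe the parities of the degrees.

First fix $\rho$ so large that the metric of the sphere is close to the Euclidean one near $M_2$. For $\gamma<P+s$ let $\ell^0_\gamma$ be the linear part of $\ell_\gamma$. As $n_\gamma\to\infty$,
$$\frac{n_\gamma}2\log\Big(1+2\sqrt{K'/n_\gamma}\,\ell_\gamma^0\Big)=-K'\ell_\gamma^2+(\text{affine in }y)+O(n_\gamma^{-1/2}).$$
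Fix these $n_\gamma$ large. What remains of $W_2$ is, up to a constant and a small error, a linear function $\lambda'(y)$. It is the limit of $\frac{n_\gamma}2\log(1+2\lambda'/n_\gamma)$ for the last value of $\gamma$. Finally choose the degrees. In this way $W_3-W_2$ becomes as close to a constant as we wish. So the sphere in $V^H$ contains a nondegenerate $W_3$-minimal copy $M_3$ of $M$, on which $v_*,x_j,v_I,v_i$ are positive.

We prescribe the parities as follows. There are $1+p+P\ge P+s$ summands with coordinates $v_*,x_j,v_I$. Assign a different one of them, $\beta(\gamma)$, to each $\gamma$, and take $d_{\gamma\beta}$ odd exactly when $\beta=\beta(\gamma)$.

\medskip\no\emph{Step 4: the submanifold.} Let $Z=G\cdot M_3$. Suppose $g\in G$ carries a point of $M_3$ to a point of $M_3$. From the component $v_*$, the factor of $g$ in $\SO(n_\gamma+1)$ preserves the line of a zonal harmonic, so it sends the pole of $S^{n_\gamma}$ to $\pm$ itself. The components $v_i$ involve only even degrees, and they show that the factor of $g$ in $G_0$ lies in $H_0$. The components $\beta(\gamma)$ then show that all the signs are $+$. So $g\in H$.

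The isotropy representation of $G/H$ has no fixed vector, so the orbits are orthogonal to $V^H$. Hence $Z$ is an embedded copy of $M\times F$ in the sphere of radius $\rho$ in $V$. Its invariant normal fields correspond exactly to the normal fields of $M_3$ in the sphere of $V^H$. Along the corresponding variations its volume is a constant multiple of $\int e^{W_3}d\vol$. The mean curvature of $Z$ is invariant and its Jacobi operator commutes with $G$. Therefore $Z$ is minimal and has no nonzero invariant Jacobi field. Rescaling to $\rho=1$ completes the proof. \qed

\section{The equation near a conormal bundle}

From now on $Z$ and $G$ are as in Theorem \ref{transfer}. We write $J$ for the Jacobi operator of $Z$, that is, the linearization of the mean curvature. It is invertible on invariant normal fields. Constants are independent of $l$. A function on $D$ is \emph{odd} if $f(a,-\eta)=-f(a,\eta)$. A normal field $\nu$ defines the odd function $f_\nu=\ip{\nu(a)}{\eta}$.

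\subsection{Coordinates}
Write points of the $1$-jet space $J^1(NZ)$ as $(u,p,v)$ with $u=(a,\eta)$. Use the normal connection to write $p\cdot du=\ip{p'}{da}+\ip{p''}{D\eta}$. The involution $(\eta,p',p'',v)\mapsto(-\eta,-p',p'',-v)$ preserves the $1$-jets of odd functions. On $\mathcal J$ we use the involution $(b,y,t)\mapsto(b,-y,-t)$.

\begin{lemma}\label{chart}
There is an embedding $\Psi$ into $\mathcal J$ of a neighbourhood of the zero section of $J^1(NZ)$ over $D$, which commutes with $G$ and with the involutions, takes the zero section to $\Lambda_0$, and satisfies:

\no(i) $\Psi^*\alpha_0=2(dv-p\cdot du)$.

\no(ii) $t=2(v-\ip{\eta}{p''})+\sigma(u,p)$, where $\sigma=O(|p|^2)$ and $\sigma=0$ for $|\eta|\le\frac12$.

\no(iii) $|y|^2=|\eta|^2+O(|p|^2)$, and $|y|=|\eta|$ for $|\eta|\ge\frac34$.

\no(iv) For $|\eta|\le\frac12$ we have $b=\exp_a(4p'')$, and $y$ is linear in $(\eta,p')$.
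\end{lemma}

\begin{proof}
In Fermi coordinates $b=\exp_a\xi$ write $\ip{y}{db}=\ip{\zeta}{da}+\ip{\eta}{D\xi}$. Put $\xi=4p''$, $\zeta=-4p'$ and $t=2(v-\ip{\eta}{p''})$. This map has all the stated properties, with $\sigma=0$, except that $k=|y|^2-|\eta|^2$ is only $O(|p|^2)$.

We remove $k$ near $|\eta|=1$ by Moser's method. Let $h_s=|\eta|^2+sk$ for $0\le s\le1$. Near the zero section, and away from $\eta=0$, the Hamiltonian field $X_{h_s}$ is transverse to the hypersurface $\ip{\eta}{p''}=0$. So there is a unique $H_s$ which vanishes on this hypersurface and satisfies $X_{h_s}H_s=k$. It is $O(|p|^3)$, invariant under $G$, and changes sign under the involution. Multiply it by a function of $|\eta|$ which is $0$ for $|\eta|\le\frac12$ and $1$ for $|\eta|\ge\frac23$. The resulting Hamiltonian flow $\phi_s$ is equivariant, and $\phi_s-\mathrm{id}=O(|p|^2)$. Where the cutoff equals $1$ we have $\frac d{ds}(h_s\circ\phi_s)=(k-X_{h_s}H_s)\circ\phi_s=0$. Lift $\phi_1$ to a map preserving $dv-p\cdot du$ and the zero section, and compose.
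\end{proof}

For a small function $f$ on $D$ let $\Lambda_f$ be the image under $\Psi$ of its $1$-jet. By (iii), $|y|=1$ exactly on $\partial D$. Define
$$\vartheta(f)=\arg\det\cM-d\,\frac\pi2,$$
using the continuous branch for which $\vartheta(0)=\sum\arctan\kappa_j(\eta)$. By Proposition \ref{lift}, the lift of $\Lambda_f$ has angle $d\pi/2+E_l(f)$, where
\begin{equation}\label{E}
E_l(f)=l\big(\cT f+\sigma(u,df)\big)+\vartheta(f),\qquad \cT f=2(f-\eta\cdot\partial_\eta f).
\end{equation}
We must solve $E_l(f)=0$. The operator $E_l$ commutes with $G$. The involution of $\mathcal J$ replaces $\cM$ by $-\overline{\cM}$, so $E_l$ takes odd functions to odd functions.

\subsection{Function spaces}
The equation degenerates at $\partial D$, where the fibres of the lift collapse. We therefore pass to the double
$$\hat D=\{(a,\eta,w)\in NZ\times\R:\ |\eta|^2+w^2=1\}.$$
Functions on $D$ are the functions on $\hat D$ which are even in $w$, and an even function of class $C^{2j}$ on $\hat D$ is of class $C^j$ on $D$ \cite{Whitney}. Let $\|\cdot\|_k$ be the norm of $C^{k,1/2}(\hat D)$. Let $\cX^k\subset C^{k,1/2}(\hat D)$ be the space of $G$-invariant functions which are even in $w$ and odd in $\eta$. Thus $\cX^6\subset C^3(D)$.

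\begin{lemma}\label{smooth}
There is a ball about $0$ in $\cX^6$ on which $\Lambda_f$ is admissible and $E_l$ is a smooth map to $\cX^4$, with $\|D^2E_l\|\le Cl$.
\end{lemma}

\begin{proof}
Only a neighbourhood of $\partial D$ needs attention. There we use coordinates $(\tau_1,\dots,\tau_{n-1},s)$ with $s=1-|\eta|^2=w^2$. We have
$$f_s=\frac{f_w}{2w},\qquad wf_{\tau s}=\tfrac12f_{\tau w},\qquad sf_{ss}=\tfrac14\Big(f_{ww}-\frac{f_w}w\Big),\qquad \frac{f_w}w=\int_0^1f_{ww}(\tau,\rho w)\,d\rho .$$
So these quantities are bounded in $C^{4,1/2}(\hat D)$ by $C\|f\|_6$. It suffices to show that $\det\cM$ is a smooth function of $\tau$, $w$, $df$, $f_{\tau\tau}$, $wf_{\tau s}$ and $sf_{ss}$.

Regard $\cM$ as a form on $T^*(NZ)$. The columns of its matrix on $\Lambda_f$ are $\cM(\partial_j)+\sum_kf_{jk}\,\cM(\partial_{p_k})$. Since $s=1-|y|^2$, the field $\partial_{p_s}$ is a multiple of the geodesic spray. Hence $\cM(\partial_{p_s})$ is a constant multiple of $\Gamma y=sy$. Also
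$$\ip{y}{\cM}=-\tfrac12\,ds+is\ip{y}{db}.$$
Use a frame of $T_bS^n$ whose last vector is $y/|y|$. Then $f_{ss}$ occurs only in the last diagonal entry, as $sf_{ss}$. The derivatives $f_{\tau s}$ occur only in the last row and the last column. Every entry of the last row carries a factor $s$, apart from the term $-\frac1{2|y|}$ on the diagonal. Dividing the last row by $w$ and multiplying the last column by $w$ gives a matrix of the required form.
\end{proof}

\subsection{Approximate solutions}
\begin{lemma}\label{model}
(i) On smooth odd functions on $D$, the kernel of $\cT$ consists of the functions $f_\nu$. Its image consists of the functions which are $O(|\eta|^3)$.

\no(ii) We have $\vartheta(0)=O(|\eta|^3)$. Also $D\vartheta(0)f_\nu-4\ip{J\nu}{\eta}$ is a second order operator in $\nu$ whose coefficients are smooth on $D$ and $O(|\eta|^3)$.
\end{lemma}

\begin{proof}
(i) The operator $\cT$ multiplies a term of degree $j$ in $\eta$ by $2(1-j)$. If $h=O(|\eta|^3)$, then $f=-\frac12\int_0^1\rho^{-2}h(a,\rho\eta)\,d\rho$ is smooth and solves $\cT f=h$.

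(ii) By \eqref{conormal}, on the conormal bundle of any submanifold we have $\vartheta=\ip{H}{y}+O(|y|^3)$, where $H$ is its mean curvature. This gives the first claim. For small $\nu$ and $|\eta|\le\frac12$, Lemma \ref{chart} shows that $\Lambda_{f_\nu}$ has $t=0$ and lies over the normal graph of $4\nu$. Being Legendrian, it is the conormal bundle of that graph. Differentiating at $\nu=0$ gives the second claim.
\end{proof}

\begin{prop}\label{formal}
For each $N$ there are smooth odd invariant functions $f_1,\dots,f_N$ on $D$ such that $F_l=\sum l^{-j}f_j$ satisfies $E_l(F_l)=O(l^{-N})$ in $C^\infty(D)$.
\end{prop}

\begin{proof}
Expand \eqref{E} in powers of $1/l$. The constant term is $\cT f_1+\vartheta(0)$, which can be made zero by Lemma \ref{model}. For $j\ge1$ the coefficient of $l^{-j}$ is
$$\cT f_{j+1}+D\vartheta(0)f_j+S_j ,$$
where $S_j$ depends only on $f_1,\dots,f_j$. On $|\eta|\le\frac12$, where $\sigma=0$, it depends only on $f_1,\dots,f_{j-1}$. Adding $f_\nu$ to $f_j$ does not disturb the earlier equations, and it changes the term linear in $\eta$ by $4\ip{J\nu}{\eta}$. So we can choose an invariant $\nu$ which removes this term, and then solve for $f_{j+1}$.
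\end{proof}

\section{Existence of the cones}

\subsection{The linearized operator}
Fix $N$ and $F_l$ as in Proposition \ref{formal}; constants may now depend on $N$. Let $g$ be the metric \eqref{metric} of $\Lambda_{F_l}$. Since $\Gamma^{-1}=I+y\otimes y/(1-|y|^2)$, and $|y|=|\eta|$ near $\partial D$, the tensor $g-\frac14dw^2$ is smooth on $D$. So $g$ is smooth on $\hat D$. It differs by $O(1/l)$ in $C^\infty(\hat D)$ from the metric of $\Lambda_0$. The latter is $\frac14(I+A_\eta^2)$ on horizontal vectors, and one quarter of the round metric on the fibres of $\hat D\to Z$.

Let $\mu$ be the measure $(1-|y|^2)^{m/2}d\vol_g$, and let $\cL$ be $2l$ plus the Laplacian of $g$ weighted by $\mu$. Thus
\begin{equation}\label{L}
\cL\varphi=\Delta_g\varphi+\frac mw\ip{\nabla w}{\nabla\varphi}+\ip{\nabla\psi_0}{\nabla\varphi}+2l\varphi,\qquad \psi_0=\frac m2\log\frac{1-|y|^2}{1-|\eta|^2}.
\end{equation}
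By Lemma \ref{chart}(iii), $\psi_0=O(1/l)$ in $C^\infty(D)$.

\begin{lemma}\label{linearization}
$DE_l(F_l)-\cL$ is a first order operator whose coefficients are $O(l^{-N})$ in $C^\infty(D)$.
\end{lemma}

\begin{proof}
Over the interior of $D$, parametrize the lifts of $\Lambda_{F_l+s\varphi}$ so that $u$ does not depend on $s$. By Lemma \ref{chart}(i) the velocity satisfies $\alpha(V)=2\varphi$, so \eqref{variation} applies. Let $(\delta b,\delta y)$ be the variation of $(b,y)$, which is linear in $d\varphi$. By \eqref{dz},
$$d\theta(V^T)=\tfrac14\,g^{jk}\Big(\ip{\Gamma^{-1}\delta y}{D_jy}+\ip{\Gamma\delta b}{\partial_jb}\Big)\,\partial_kE_l(F_l).$$
The inverse metric is smooth on $D$, and $\ip{y}{\delta y}=0$ near $\partial D$. So this term is an operator of the kind stated. It now follows from \eqref{variation} that $\Delta_\Sigma\varphi$ is the pull-back of a function on $D$. Integrating against other such functions and using Proposition \ref{lift}(ii), we identify it with the weighted Laplacian of $\varphi$.
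\end{proof}

The apparent singularity in \eqref{L} is that of polar coordinates. Let $\hat S$ be the unit sphere bundle of $NZ\oplus\R^{m+1}$, so that $D=\hat S/\mathrm O(m+1)$. The metric $g+\frac14w^2g_{S^m}$ is smooth on $\hat S$, and $\cL$ is the restriction to $\mathrm O(m+1)$-invariant functions of a self-adjoint elliptic operator on this closed manifold. That operator commutes with all our symmetries. Hence $\cL:\cX^6\to\cX^4$ is Fredholm of index zero, and the maximum principle can be used without boundary conditions on $\partial D$.

\begin{prop}\label{inverse}
There is an exponent $a$, independent of $N\ge1$, such that for large $l$ the operator $\cL:\cX^6\to\cX^4$ is invertible and $\|\cL^{-1}\|\le Cl^a$.
\end{prop}

\begin{proof}
Put $\eps=l^{-1/2}$, and let $\cL\varphi=\chi$ with $\varphi\in\cX^6$.

\medskip\no\emph{Step 1: the $L^2$ estimate.} Let $c=n-d$. On each fibre of $D$ let $\omega$ be the push-forward of the round probability measure of $S^{c+m}$, the fibre of $\hat S$. After multiplying $\mu$ by a constant we have $d\mu=e^\psi\,d\omega\,d\vol_Z$, where
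$$\psi=\tfrac12\log\det(I+A_\eta^2)+O(1/l)\quad\text{in }C^\infty(D)$$
is even in $\eta$. Note that $\int|\eta|^{2j}d\omega\le C\eps^{2j}$. In this step unlabelled norms and inner products of functions are those of $L^2(\mu)$. We claim that
\begin{equation}\label{L2}
\|\varphi\|\le C\|\chi\| .
\end{equation}

Write $\varphi=f_\nu+h$, where the invariant field $\nu$ is chosen so that $\int h\,\eta\,e^{\psi/2}d\omega=0$ on each fibre. As a function on $S^{c+m}$, $e^{\psi/2}h$ is odd and orthogonal to the linear functions. It therefore involves only harmonics of degree at least $3$, whose eigenvalues exceed $3m$. The fibre metric is $\frac14+O(1/l)$ times the round one, and $\nabla\psi$ is bounded. Hence
$$\sqrt{12m}\,\|h\|\le(1+C/l)\|\nabla h\|+C\|h\| .$$
Since $12m=6l-O(1)$, for large $l$ we obtain
\begin{equation}\label{coercive}
5l\|h\|^2\le\|\nabla h\|^2,\qquad -\ip{\cL h}{h}\ge\tfrac35\|\nabla h\|^2 .
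\end{equation}

Next we compute $\cL f_\nu$ from \eqref{E}. We have $\cT f_\nu=0$. The term $l\sigma$ contributes an operator with bounded coefficients, supported in $|\eta|\ge\frac12$. Also $D\vartheta(F_l)=D\vartheta(0)+O(1/l)$. So by Lemmas \ref{model} and \ref{linearization},
$$\cL f_\nu=4\ip{J\nu}{\eta}+\mathcal R\nu .$$
Here $\mathcal R$ is a second order operator in $\nu$ whose coefficients, and their horizontal derivatives, are $O(|\eta|^2+\eps^2)$. Parallel transport preserves $\omega$, so we may integrate by parts once in the horizontal directions. For any operator $\mathcal R$ of this kind and any function $k$ this gives
$$|\ip{\mathcal R\nu}{k}|\le C\eps^2\|\nu\|_{H^1(Z)}\big(\|k\|+\|\nabla^{\mathrm{hor}}k\|\big).$$
When we pair $\ip{J\nu}{\eta}$ with $k$, replacing the weight $e^\psi$ by $e^{\psi/2}$ or by $1$ produces an error of the same kind. We make the first replacement for $k=h$ and the second for $k=f_{\nu'}$, and find
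\begin{gather}
|\ip{\cL f_\nu}{h}|\le C\eps^2\|\nu\|_{H^1}\|\nabla h\|,\label{cross}\\
\Big|\ip{\cL f_\nu}{f_{\nu'}}-\frac4{c+m+1}\int_Z\ip{J\nu}{\nu'}\Big|\le C\eps^3\|\nu\|_{H^1}\|\nu'\|_{H^1}.\label{diag}
\end{gather}
These hold for all normal fields $\nu,\nu'$.

Pair $\cL\varphi=\chi$ with $h$. By \eqref{coercive} and \eqref{cross},
$$\|\nabla h\|\le C\big(\eps\|\chi\|+\eps^2\|\nu\|_{H^1}\big).$$
Now pair it with $f_{\nu'}$ for invariant $\nu'$. Since $J$ is an isomorphism from $H^1$ to $H^{-1}$ on invariant fields, \eqref{cross} and \eqref{diag} give
$$\eps^2\|\nu\|_{H^1}\le C\big(\eps\|\chi\|+\eps^3\|\nu\|_{H^1}+\eps^2\|\nabla h\|\big).$$
For small $\eps$ it follows that $\eps\|\nu\|_{H^1}+\|h\|\le C\|\chi\|$, which proves \eqref{L2}. In particular $\cL$ is injective, and hence invertible.

\medskip\no\emph{Step 2: the uniform estimate.} We have $|\nabla w|^2=4|\eta|^2+O(1/l)$, so by \eqref{L}
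$$\cL|\eta|^2=-8m|\eta|^2+2l|\eta|^2+O(1)=-2l|\eta|^2+O(1).$$
Fix $R\ge1$ so that $\cL|\eta|^2\le-l|\eta|^2$ for $|\eta|\ge R\eps$. The maximum principle for $\varphi/|\eta|^2$ on this part of $\hat S$ gives
$$\sup_D|\varphi|\le Cl\Big(\sup_{|\eta|\le R\eps}|\varphi|+\sup_D|\chi|\Big).$$
On $|\eta|\le2R\eps$ the measure $\mu$ is bounded below by a fixed multiple of $d\vol_g$. After dilating lengths by $1/\eps$, the operator $\eps^2\cL$ is uniformly elliptic there with bounded coefficients. The interior estimate in the $n$-dimensional manifold $D$, together with \eqref{L2}, gives
$$\sup_{|\eta|\le R\eps}|\varphi|\le C\big(\eps^{-n/2}\|\varphi\|+\sup|\chi|\big)\le C\eps^{-n/2}\sup|\chi| .$$
Thus $\sup|\varphi|\le Cl^{1+n/4}\sup|\chi|$.

\medskip\no\emph{Step 3: the Schauder estimate.} We use the fact that Schauder estimates for the Laplacian do not depend on the dimension (compare \cite{CDP}). Let
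$$B=\partial_w^2+\frac mw\,\partial_w+\Delta_\tau\quad\text{on }\R\times\R^{n-1}.$$
We claim that compactly supported functions $k$ which are even in $w$ satisfy
\begin{equation}\label{schauder}
\|k\|_6\le C\|(1-B)k\|_4 ,
\end{equation}
with $C$ independent of $m$.

Extend $k$ radially to $\R^{m+1}\times\R^{n-1}$, where $B$ becomes the Laplacian. Define H\"older norms there using derivatives $\partial_e^j$ along single unit vectors $e$. Two points and a direction involve at most three dimensions of $\R^{m+1}$. So these norms equal those of the radial extension to $\R^3\times\R^{n-1}$, and they are equivalent to the norms of $k$ uniformly in $m$. The heat kernel is a product of one-dimensional kernels. Hence for unit vectors $e,e'$, and with absolute constants,
$$|\partial_e^2e^{t\Delta}\phi|\le Ct^{-3/4}[\phi]_{1/2},\qquad |\partial_{e'}\partial_e^2e^{t\Delta}\phi|\le Ct^{-5/4}[\phi]_{1/2}.$$
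Write $k=\int_0^\infty e^{-t}e^{t\Delta}(1-\Delta)k\,dt$. To compare $\partial_e^2k$ at two points $x,x'$, split the integral at $t=|x-x'|^2$. This bounds $k$ in $C^{2,1/2}$ by $(1-\Delta)k$ in $C^{0,1/2}$. Applying the bound to $\partial_e^jk$ for $j\le4$ proves \eqref{schauder}.

Along $w=0$ we have $g^{ww}=4+O(w^2)$ and $g^{w\tau}=O(w)$. So near any point of this hypersurface, after a linear change of $\tau$, the operator $\cL-4B$ is a sum of two terms. One is a second order operator whose coefficients are bounded in $C^\infty$ and vanish at the point. The other is a first order operator whose coefficients are smooth and $O(l)$. Away from $w=0$, $\cL$ is uniformly elliptic with lower order coefficients $O(l)$. Use \eqref{schauder} and the usual Schauder estimate, with a partition of unity which is even in $w$ and independent of $l$. The result is
$$\|\varphi\|_6\le C\|\chi\|_4+Cl\|\varphi\|_5 .$$
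By interpolation $\|\varphi\|_6\le C\|\chi\|_4+Cl^{7}\sup|\varphi|$. Together with Step 2 this proves the proposition.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{transfer}]
Choose $N>2a+1$. By Lemma \ref{linearization} and Proposition \ref{inverse}, for large $l$ the inverse of $DE_l(F_l)$ has norm $O(l^a)$. We also have $\|E_l(F_l)\|_4=O(l^{-N})$ and $\|D^2E_l\|=O(l)$. The contraction mapping principle gives $f\in\cX^6$ with
$$E_l(f)=0,\qquad \|f-F_l\|_6=O(l^{a-N}).$$
In particular $f=O(1/l)$ in $C^3(D)$, and $\Lambda_f$ is admissible. Its lift $\Sigma$ is a closed $C^2$ Legendrian submanifold with constant angle. It is therefore minimal, and hence real analytic \cite{Morrey}. After multiplication by a unit scalar it is special Legendrian.

On $\Lambda_f$ the function $e^{2it}(y+ib)$ is $C^1$-close to the embedding $(a,\eta)\mapsto\eta+ia$ of $D$. So it is injective, and $\Sigma$ is embedded by Proposition \ref{lift}(iii). The same holds for $\Lambda_{sf}$ with $0\le s\le1$. The lifts of these form an isotopy from $\Sigma_Z$ to $\Sigma$.
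\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Embed $M$ in a Euclidean space with codimension at least $r+2$. The boundary $M'$ of a tubular neighbourhood is a closed connected hypersurface, and it fibres over $M$ with fibre an $r$-connected sphere. Proposition \ref{input} gives a submanifold $Z\cong M'\times F$ to which Theorem \ref{transfer} applies. For all large $l$ admitting a Clifford system we obtain an embedded special Legendrian submanifold $\Sigma\subset S^{2l-1}$. By Theorem \ref{austere} it fibres over $Z$, with $r$-connected fibre once $l$ is large. The composition $\Sigma\to Z\to M'\to M$ is a proper submersion, hence a fibre bundle. Its fibre is $r$-connected because the fibres of the three maps are.
\end{proof}

\begin{proof}[Proof of Theorem \ref{groups}]
(i) Embed $X$ in a Euclidean space of large dimension, and let $M$ be the boundary of a smooth regular neighbourhood. By general position the retraction $M\to X$ induces isomorphisms on $\pi_j$ for $j\le r$. Apply Theorem \ref{main}. Every finitely presented group is the fundamental group of a finite complex.

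(ii) Let $\Sigma$ be the link just constructed. By a theorem of Haskins \cite{Haskins},
$$L=\{\zeta z:\ z\in\Sigma,\ \mathrm{Im}(\zeta^l)=1,\ 0<\arg\zeta<\pi/l\}$$
is a properly immersed special Lagrangian copy of $\Sigma\times\R$, asymptotic to the cones on $\Sigma$ and $e^{i\pi/l}\Sigma$. It is embedded provided that $e^{is}\Sigma$ is disjoint from $\Sigma$ for $0<|s|\le\pi/l$.

Consider the map $(s,a,\eta)\mapsto e^{2is}(\eta+ia)$. At $s=0$ the real part of its $s$-derivative is $-2a$, while the real parts of its derivatives along $D$ are orthogonal to $a$. So it embeds $[-s_0,s_0]\times D$ for some $s_0>0$ independent of $l$. For large $l$ the same is true of the $C^1$-close map $e^{2is}e^{2it}(y+ib)$ defined by $\Lambda_f$. By Proposition \ref{lift}(iii), $e^{is}\Sigma$ and $\Sigma$ are disjoint for $0<|s|\le s_0$. Taking $l\ge\pi/s_0$ completes the proof.
\end{proof}

\end{document}
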